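\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Gnp}{\mathcal{G}_{n,p}}

\title{Rigidity of quasi-isometric embeddings\\ of random right-angled Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

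\begin{abstract}
Let $W_\Gamma$ be the right-angled Coxeter group of an Erd\H{o}s--R\'enyi random graph $\Gamma\sim\Gnp$, where $n^{-\alpha}\le p\le 1-\varepsilon$ and $\alpha>0$ is a small absolute constant. We prove that a.a.s.\ every quasi-isometric embedding of $W_\Gamma$ into itself is at bounded distance from a left multiplication, and that $W_\Gamma$ does not quasi-isometrically embed in an independent copy. The embeddings are not assumed to be coarsely surjective, and our main theorem allows the target to have larger rank than the source.

It follows that almost every right-angled Coxeter group is quasi-isometrically co-Hopfian and is not quasi-isometric to any right-angled Artin group. In our range of $p$, which includes $p=1/2$, this answers a question of Behrstock, \c{C}i\c{c}eksiz and Falgas-Ravry.
\end{abstract}

\section{Introduction}

A finite graph $\Gamma=(V,E)$ determines a \emph{right-angled Coxeter group (RACG)} $W_\Gamma$. It is generated by one involution for each vertex, and the only further relations say that adjacent vertices commute. For $A\subseteq V$ we write $W_A$ for the subgroup generated by $A$, which is the RACG of the subgraph induced on $A$. Let $\Gamma\sim\Gnp$, so that $V=[n]$ and each edge is present independently with probability $p$. Then $W_\Gamma$ is a \emph{random RACG}, a model going back to Charney and Farber~\cite{CF}. The case $p=1/2$ is the uniform distribution on presentation graphs.

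Much of the known geometry of these groups is read off from the induced squares of $\Gamma$. This is so for thickness~\cite{BHS1}, for quadratic divergence~\cite{BFHS,BFS} and for Morse subgroups~\cite{Susse}. Behrstock, \c{C}i\c{c}eksiz and Falgas-Ravry~\cite{BCF} located the threshold at which the squares of $\Gamma$ become connected to one another. Using work of Fioravanti, Levcovitz and Sageev~\cite{FLS}, they also showed that the cubical coarse median structure of a random RACG is unique for a wide range of $p$. Above their threshold the squares no longer distinguish $W_\Gamma$ from a right-angled Artin group (RAAG), and they ask whether $W_\Gamma$ is then virtually a RAAG, or at least quasi-isometric to one~\cite[Question~1.2]{BCF}.

Behind this question lies the problem of finding all quasi-isometries of a random RACG. We solve the harder problem of finding all its quasi-isometric \emph{embeddings} into itself. Groups carry their word metrics, and a map $f$ is a \emph{$K$-embedding} if
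\[K^{-1}d(x,y)-K\le d(f(x),f(y))\le Kd(x,y)+K\qquad\text{for all }x,y.\]

\begin{theorem}[Rigidity of embeddings]\label{thm:main}
There is an absolute constant $\alpha>0$ with the following property. Fix $\varepsilon>0$, let $n^{-\alpha}\le p\le1-\varepsilon$, and let $\Gamma\sim\Gnp$. Let $A\subseteq[n]$ be a set, not depending on $\Gamma$, with
\[|A|\ge n\exp\bigl(-(\log n)^{1/4}\bigr).\]
Then a.a.s.\ the following holds. For every $K$ there is $D=D(K,\Gamma)$ such that for every $K$-embedding $f\colon W_A\to W_\Gamma$ there is $g\in W_\Gamma$ with $d(f(x),gx)\le D$ for all $x\in W_A$.
\end{theorem}

\begin{corollary}\label{cor:main}
For $p$ as in Theorem~\ref{thm:main} and $\Gamma\sim\Gnp$, the following hold a.a.s.
\begin{enumerate}[(i)]
\item Every quasi-isometric embedding $W_\Gamma\to W_\Gamma$ is at bounded distance from left multiplication by a unique element. In particular, it is a quasi-isometry.
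\item If $\Lambda\sim\mathcal G_{n',p}$ is independent of $\Gamma$ and $n'\le n\exp((\log n)^{1/5})$, then there is no quasi-isometric embedding $W_\Gamma\to W_\Lambda$.
\item Every finitely generated group quasi-isometric to $W_\Gamma$ has a homomorphism to $W_\Gamma$ with finite kernel and image of finite index.
\item $W_\Gamma$ is not quasi-isometric to any RAAG.
\end{enumerate}
\end{corollary}

Part (iv) answers both halves of the question above in the negative, for $p$ in our range. In part (ii) the randomness of the target matters: by a theorem of Rull~\cite{Rull}, every RACG quasi-isometrically embeds in a product of finitely many locally finite trees.

\medskip

Quasi-isometries of right-angled groups have been studied extensively. Bounds and Xie~\cite{BX} proved quasi-isometric rigidity for the RACGs of thick generalized polygons. Bestvina, Kleiner and Sageev~\cite{BKS} and Huang~\cite{Huang1} classified large families of RAAGs up to quasi-isometry. Obstructions to a RACG being quasi-isometric to a RAAG are given in~\cite{CDEK,Mu}.

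Much less is known about embeddings, for which there is no quasi-inverse to work with. Rigidity theorems were obtained by Fisher and Whyte~\cite{FW} for symmetric spaces, by Kapovich and Lukyanenko~\cite{KL} for non-uniform rank one lattices, and by Bowditch~\cite{Bow} for mapping class groups. Li, Yu and Zheng~\cite{LYZ} treat random subsets of products of trees. The work closest to ours is that of Bader, Bensaid and Petyt~\cite{BBP1,BBP2}, who study embeddings between cube complexes of equal rank and, among other results, describe all self-embeddings of the RAAGs defined by cycles. Their method, like the quasiflat theorems of~\cite{Huang2,BHS2}, rests on flats of top rank, and it requires these flats to branch.

That approach is not available here. The largest flats of a random RACG come from extremal subgraphs of $\Gamma$, which are rare, and in Theorem~\ref{thm:main} the rank of the target may exceed that of the source by an unbounded amount (Remark~\ref{rem:rank}). We work instead with flats of \emph{nearly} maximal dimension. These are plentiful, and the subgraphs carrying them have an overlap gap: any two are almost equal or almost disjoint. Such gaps are familiar for independent sets in random graphs~\cite{CE,GS}. Here the gap replaces maximality as the source of rigidity.

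\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and states the tools we quote. Section~\ref{sec:main} opens with an outline of the argument and then proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Section~\ref{sec:conclusion} lists some problems that remain open.

\section{Preliminaries and definitions}\label{sec:prelim}

\subsection{Graph theoretic notions and notation}
We write $N(v)$ for the set of neighbours of $v$ in $\Gamma$. A \emph{non-edge} is a pair $e$ of distinct non-adjacent vertices, and $\lk(e)$ is their set of common neighbours. Two disjoint sets are \emph{joined} if all edges between them are present. Thus two non-edges are joined exactly when they are adjacent in the square graph $T_1(\Gamma)$ of~\cite{BCF}.

An \emph{$m$-octahedron} is a union $O$ of $m$ pairwise joined non-edges. The group $W_O$ is a product of $m$ infinite dihedral groups, and is isometric to $\Z^m$. (We always use the $\ell^1$ norm.) For $h\ge0$ put
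\[O(h)=\{v\in V:\ |O\setminus N(v)|\le h\}.\]
Note that $O\subseteq O(2)$.

\subsection{Walls and lines}
We identify $W=W_\Gamma$ with the vertex set of its Cayley graph, the $1$-skeleton of the CAT(0) cube complex known as the Davis complex. Its hyperplanes are called \emph{walls}. Each wall has a \emph{label} in $V$, the common label of its dual edges, and has two \emph{sides}. A wall \emph{cuts} a set if it separates two of its points. Two walls \emph{cross} if all four intersections of their sides are non-empty. We write $d(x,H)$ for the distance from $x$ to the side of $H$ not containing $x$.

Let $d_c(x,y)$ be the number of walls with label $c$ separating $x$ from $y$, and let $\diam_c$ denote diameter with respect to $d_c$. We use the following standard facts freely; see~\cite{Davis,Roller}.
\begin{enumerate}[(W1)]
\item We have $d=\sum_c d_c$. Crossing walls have adjacent labels.
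\item Sides of walls and cosets $gW_U$ are convex. A convex set lies in a coset of $W_U$ if and only if all walls cutting it have labels in $U$. Finitely many pairwise intersecting convex sets have a common point (Helly's property).
\item If $\pi$ is the nearest point projection to a convex set $P$, then the walls separating $\pi x$ from $\pi y$ are those that separate $x$ from $y$ and cut $P$. Every wall met by a shortest path between two disjoint convex sets separates these sets.
\item We have $d_c\le1+\sum_{c'\notin N(c)\cup\{c\}}d_{c'}$, since any two occurrences of $c$ in a reduced word are separated by a letter not commuting with $c$.
\item If $c,c'$ are equal or non-adjacent, then $d_c+d_{c'}$ is \emph{tree-like}: for any four points, the two largest of the three sums of opposite distances are equal.
\end{enumerate}
For a non-edge $e$, a coset $L=xW_e$ is a \emph{line of type $e$}. If $h\in W_{\lk(e)}$, then $Lh=xhW_e$ is again a line of type $e$, and we call it \emph{parallel} to $L$.

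\subsection{Rescaled limits}
\begin{definition}
A \emph{system} on a set $X\subseteq\R^k$ is a family $\delta=(\delta_c)_{c\in V}$ of pseudometrics on $X$ such that:
\begin{itemize}
\item their sum $|\delta|$ satisfies $|\delta|(x,y)\le K\|x-y\|$ for some $K$;
\item $\delta_c\le\sum_{c'\notin N(c)\cup\{c\}}\delta_{c'}$ for every $c$;
\item $\delta_c+\delta_{c'}$ is tree-like whenever $c,c'$ are equal or non-adjacent.
\end{itemize}
The system is \emph{non-degenerate} if also $|\delta|(x,y)\ge\|x-y\|/K$ for some $K$.
\end{definition}

Suppose that $\phi_j\colon\Z^k\to W$ satisfy the upper bound in the definition of a $K$-embedding, and that $\rho_j\to\infty$. By the Arzel\`a--Ascoli argument, along a subsequence the functions
\[\rho_j^{-1}d_c\bigl(\phi_j(\lfloor\rho_jx\rfloor),\phi_j(\lfloor\rho_jy\rfloor)\bigr)\]
converge locally uniformly to a system on $\R^k$, the \emph{limit of $\phi_j$ at scale $\rho_j$}. It is non-degenerate if the $\phi_j$ are $K$-embeddings. We pass to subsequences without further comment.

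\begin{lemma}\label{lem:diff}
Let $\delta$ be a system on an open subset of $\R^k$. At almost every point $x$ there are linear functionals $\lambda_c$ with
\[\delta_c(y,z)=|\lambda_c(y-z)|+o(\|y-x\|+\|z-x\|).\]
If $\lambda_c$ and $\lambda_{c'}$ are linearly independent, then $c$ and $c'$ are adjacent. If $\lambda_{c_1},\dots,\lambda_{c_m}$ are linearly independent, then there is an $m$-octahedron $\bigcup_i\{c_i,c_i'\}$ in which each $\lambda_{c_i'}$ is a non-zero multiple of $\lambda_{c_i}$.
\end{lemma}

\begin{proof}
Kirchheim's metric differentiability theorem~\cite[Theorem~2]{Kirchheim} gives the expansion with a seminorm in place of $|\lambda_c|$. This seminorm is tree-like. A tree-like normed space has dimension at most one, so the seminorm has the form $|\lambda_c|$. Applying the same remark to $|\lambda_c|+|\lambda_{c'}|$ proves the second assertion. Finally, if $\lambda_{c_i}\neq0$, then the second property of a system gives $c_i'\notin N(c_i)\cup\{c_i\}$ with $\lambda_{c_i'}\ne0$. By the second assertion, $\lambda_{c_i'}$ is proportional to $\lambda_{c_i}$, and the non-edges $\{c_i,c_i'\}$ are pairwise joined.
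\end{proof}

The \emph{rank} of $\delta$ at $x$ is the dimension of the span of the $\lambda_c$. It equals $k$ when $\delta$ is non-degenerate. If $F$ is a map to $\R^k$ that is Lipschitz with respect to $|\delta|$, then almost everywhere the rank of $DF$ is at most the rank of $\delta$.

\subsection{Probabilistic, analytic and topological tools}
A sequence of events holds \emph{a.a.s.}\ if its probability tends to $1$. Besides the Chernoff bound and the bounded differences inequality, we use three results.

\begin{proposition}[Janson's inequality {\cite[Theorem~2.18]{JLR}}]
Consider a finite family of edge sets in a random graph with independent edges, and let $\mu$ be the expected number of members that are present. Let $\Delta$ be the sum, over ordered pairs of intersecting (possibly equal) members, of the probability that both are present. Then no member is present with probability at most $\exp(-\mu^2/\Delta)$.
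\end{proposition}

\begin{proposition}[Piola identity]\label{prop:piola}
If $F\colon\R^k\to\R^k$ is Lipschitz, then the rows of the cofactor matrix of $DF$ are divergence-free in the sense of distributions.
\end{proposition}
\noindent For smooth maps see~\cite[\S8.1.4]{Evans}. The Lipschitz case follows by mollification.

\begin{proposition}[Coloured Tverberg theorem {\cite{ZV}, \cite[\S6.8]{Mat}}]\label{prop:tverberg}
Let $t$ be prime and let $J$ be the simplicial join of $m+1$ sets of $2t-1$ points each. For every continuous map $J\to\R^m$ there are $t$ points of $J$, lying in pairwise disjoint faces, that have the same image.
\end{proposition}

\section{Rigidity of quasi-isometric embeddings}\label{sec:main}

\subsection{Proof outline}
The aim is to show that an embedding $f$ sends a line of type $e$ to a set cut by only boundedly many walls with labels outside $e$. Once this is known, $f$ can be recovered from its effect on lines (Section~\ref{sec:final}).

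We first show that a quasiflat of nearly maximal dimension stays close to a coset of $W_U$, where $U$ is only slightly larger than an octahedron (Section~\ref{sec:flats}). Each line lies both in such a flat and in a large product with many tree factors. The coloured Tverberg theorem prevents the two associated octahedra from being almost equal, so by the overlap gap they are almost disjoint. Hence only a few labels can occur often on the image of any one line (Section~\ref{sec:few}).

This bound lets us run an increment argument (Section~\ref{sec:own}). If a line used a label other than its own, we could find a large induced subgraph of the square graph together with an approximate homomorphism from it to a disjoint part of $\Gamma$. A random graph admits no such map.

\subsection{Properties of the random graph}
Set
\[r=\frac{\log n}{\log(1/p)},\quad u=\lceil r^{1/3}\rceil,\quad k_0=\lfloor r\rfloor-4u,\quad k_1=k_0-40u,\quad s=400u,\quad q=p^4 .\]
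Thus $p^r=1/n$. Since $\log(1/p)\ge\varepsilon$, we have $r\le\varepsilon^{-1}\log n$. Fix $\theta\in(0,1/8]$ with $\theta\log(2\mathrm e/\theta)\le\varepsilon/8$. Implicit constants depend only on $\varepsilon$.

We prove Theorem~\ref{thm:main} assuming that $r\ge r_0(\varepsilon)$ for a sufficiently large constant $r_0(\varepsilon)$. This suffices, with $\alpha=1/r_0(1/2)$: when $p\le1/2$ we may take $\varepsilon=1/2$, and when $p>1/2$ we have $r\ge\log_2n$. Two consequences of this assumption are used repeatedly. Any fixed power of $r$ is at most $p^{-u/2}$, and any quantity of the form $p^{O(u^2)}=n^{-O(r^{-1/3})}$ is at least $n^{-1/20}$.

Call a set of vertices \emph{large} if it has at least $np^{3u}$ elements.

\begin{proposition}\label{prop:random}
A.a.s.\ $\Gamma$ has the following properties.
\begin{enumerate}[(R1)]
\item If $S,S'\subseteq V$ are disjoint, $|S|\le4$ and $|S'|\le2$, then at least $np^{2u}$ vertices of $A\setminus S'$ are adjacent to all of $S$ and to none of $S'$.
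\item No clique has more than $3r$ vertices.
\item Every large set contains an induced complete multipartite graph with any prescribed part sizes from $\{2,3\}$ whose sum is at most $2r-8u$.
\item We have $|O(\theta r)\setminus O|<20u$ for every $k_0$-octahedron $O$, and $|O(\theta r)\setminus O|<180u$ for every $k_1$-octahedron $O$.
\item If $O_0$ is a $k_0$-octahedron and $O_1$ is a $k_1$-octahedron, then $|O_0\cap O_1|<200u$ or $|O_1\setminus O_0|<200u$.
\item Let $e_1,\dots,e_t$ be disjoint pairs of vertices, with $t\ge\sqrt n$.
\begin{enumerate}[(a)]
\item At least half of the $e_i$ are joined to at least $qt/2$ of the others.
\item If $z_1,\dots,z_t$ are vertices outside $\bigcup_ie_i$, not necessarily distinct, then there are at least $qt^2/(16r)$ pairs $\{i,j\}$ such that $e_i,e_j$ are joined and $z_iz_j$ is not an edge.
\end{enumerate}
\end{enumerate}
\end{proposition}

\begin{proof}
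\textbf{(R1) and (R2).} We have $p^u\le\exp(-\varepsilon^{2/3}(\log n)^{1/3})$, so $|A|\ge np^u$ for large $n$. The count in (R1) is binomial with mean at least $(|A|-6)p^4\varepsilon^2\ge2np^{2u}\ge n^{0.9}$, so (R1) follows from the Chernoff bound and a union bound. The expected number of $m$-cliques is at most $p^{m((m-1)/2-r)}$, which gives (R2).

\textbf{(R3).} Fix a large set $B$ and part sizes $a_1,\dots,a_t$ with sum $v\le2r-8u$. Adding parts if necessary, assume $v\ge r$. Choose disjoint sets $V_1,\dots,V_t\subseteq B$ of size $M=\lfloor|B|/t\rfloor$, so that $M\ge np^{3u}/(2r)\ge n^{0.9}$, and expose the edges inside each of them. Put $\gamma=\varepsilon^3/20$. By the bounded differences inequality, with probability $1-\exp(-\Omega(M^2))$ each $V_i$ contains at least $\gamma M^{a_i}$ independent sets of size $a_i$. Condition on such an outcome.

A \emph{candidate} is a choice of one such independent set in each $V_i$, and it requires all edges between its parts. A uniformly random candidate contains $j$ given vertices with probability at most $(\gamma M)^{-j}$. Two candidates with $j$ common vertices have at most $\binom j2$ required edges in common. In Janson's inequality we therefore have
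\[\frac{\Delta}{\mu^2}\le\sum_{j=2}^v\tau_j,\qquad\text{where }\tau_j=\Bigl(\frac{v\,p^{-(j-1)/2}}{\gamma M}\Bigr)^j .\]
Here $\tau_2\le n^{-3/2}$. Since $p^{-v/2}\le np^{4u}$, also $\tau_v\le(4r^2p^u/\gamma)^v\le p^{2v}\le n^{-2}$. As $\log\tau_j$ is convex in $j$, we get $\Delta/\mu^2\le2rn^{-3/2}\le n^{-4/3}$. So the failure probability is $O(\exp(-n^{4/3}))$, small enough for a union bound over all $B$ and all part sizes.

\textbf{(R4).} For $m\le r$, the expected number of $m$-octahedra is at most
\begin{equation}\label{eq:oct}
n^{2m}p^{2m(m-1)}=p^{-2m(r-m+1)}\le n^{2(r-m+1)}.
\end{equation}
This is at most $n^{9u}$ for $m=k_0$ and at most $n^{89u}$ for $m=k_1$. Given such an octahedron $O$, the vertices outside $O$ lie in $O(\theta r)$ independently, each with probability at most
\[(2\mathrm e/\theta)^{\theta r}p^{2k_1-\theta r}\le p^{3r/2}=n^{-3/2}.\]
So at least $j$ of them do with probability at most $n^{-j/2}$. Take $j=20u$ and $j=180u$ respectively.

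\textbf{(R5).} Let $j=|O_0\cap O_1|$ and $i=|O_1\setminus O_0|$, so that $i+j=2k_1$. Given $O_0$, there are at most $2^{2r}(2rn)^i$ ways to choose $O_1$ together with the non-neighbour in $O_1$ of each of its $i$ new vertices. At least $ij+\binom i2-i=i\bigl(k_1+(j-3)/2\bigr)$ pairs meeting the new vertices must then be edges. Using $2^{2r}\le n^u$, $2r\le p^{-u}$ and $n=p^{-r}$, the expected number of such pairs $(O_0,O_1)$ is at most
\[n^{10u}\,p^{\,i(j/2-46u)}.\]
If $i,j\ge200u$, then $i(j/2-46u)\ge ij/4\ge 50uk_1\ge25ur$, so this expectation is at most $n^{-15u}$. Now sum over $i$.

\textbf{(R6).} Fix the $e_i$. The events that $e_i,e_j$ are joined are independent, and each has probability $q$. If (a) fails, then some $\lceil t/2\rceil$ of the $e_i$ are joined on average to fewer than $qt/2$ others. By the Chernoff bound this has probability at most $2^t\exp(-\Omega(qt^2))$.

For (b), fix the $z_i$ too and expose the edges between them. We may assume that they span no clique of order greater than $3r$. By Tur\'an's theorem there are then at least $t^2/(6r)-t/2\ge t^2/(8r)$ pairs $\{i,j\}$ for which $z_iz_j$ is not an edge. The edges between the $e_i$ are still unexposed, so (b) fails with probability at most $\exp(-qt^2/(64r))$. There are at most $n^{3t}$ choices for the $e_i$ and $z_i$, and $qt/r\ge n^{1/4}$, so a union bound finishes the proof.
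\end{proof}

\begin{remark}\label{rem:rank}
For constant $p$, the computations for (R3) and \eqref{eq:oct} show that the largest octahedron in $\mathcal G_{m,p}$ a.a.s.\ has $\log m/\log(1/p)+O(\log\log m)$ parts. This number is the rank of the RACG, that is, the largest dimension of a flat. For the smallest sets $A$ allowed in Theorem~\ref{thm:main}, the ranks of $W_A$ and $W_\Gamma$ thus differ by an amount of order $(\log n)^{1/4}$.
\end{remark}

From now on $n$ is large and $\Gamma$ is a fixed graph satisfying (R1)--(R6). The rest of the argument is deterministic. We fix $K$, and all constants $D,D_0,D_1,\dots$ depend only on $K$ and $\Gamma$.

\subsection{Quasiflats below the top rank}\label{sec:flats}
Call $U\subseteq V$ \emph{$k$-closed} if every vertex outside $U$ has at most $2k-3$ neighbours in $U$. The next result holds for every finite graph. It is an analogue, in higher dimensions, of the fact that quasiflats in a relatively hyperbolic group stay near peripheral cosets~\cite{DS}. For other results on quasiflats below the top rank, see~\cite{HKS}.

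\begin{proposition}\label{prop:flats}
For each $k\ge2$ there is $D$ such that the following hold for every $K$-embedding $\phi\colon\Z^k\to W$.
\begin{enumerate}[(i)]
\item Let $U$ be $k$-closed and let $P$ be a coset of $W_U$. If $\phi$ maps a half-space of $\Z^k$ into a bounded neighbourhood of $P$, then $\phi(\Z^k)$ lies within distance $D$ of $P$.
\item There is a $k$-octahedron $O$ such that, for every $k$-closed $U\supseteq O(2)$, the set $\phi(\Z^k)$ lies within distance $D$ of a coset of $W_U$.
\end{enumerate}
\end{proposition}

We begin with a statement about limits. Let $U$ be $k$-closed, let $\phi_j\colon\Z^k\to W$ be $K$-embeddings, and let $P_j$ be cosets of $W_U$ with projections $\pi_j$. Suppose that $\rho_j\to\infty$ and $d(\phi_j(0),P_j)=O(\rho_j)$. Let $\delta$ and $\delta^\pi$ be the limits of $\phi_j$ and $\pi_j\phi_j$ at scale $\rho_j$, and put
\[\beta(x)=\lim_j\rho_j^{-1}d\bigl(\phi_j(\lfloor\rho_jx\rfloor),P_j\bigr).\]
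The function $\beta$ is Lipschitz, and
\begin{equation}\label{eq:beta}
\|x-y\|\le K|\delta|(x,y)\le K\bigl(|\delta^\pi|(x,y)+\beta(x)+\beta(y)\bigr).
\end{equation}

\begin{lemma}\label{lem:piola}
If $\delta^\pi$ has rank $k$ on a set of positive measure, then $\beta\equiv0$.
\end{lemma}

\begin{proof}
Let $E=\beta^{-1}(0)$. We claim that $\delta^\pi$ has rank at most $k-2$ almost everywhere outside $E$. Let $x\notin E$. For large $j$, at least $\beta(x)\rho_j/(2n)$ walls with a common label separate $\phi_j(\lfloor\rho_jx\rfloor)$ from $P_j$. These walls are nested. The one nearest to $P_j$ therefore has a side $C_j$ that misses $P_j$ and contains $\phi_j(\lfloor\rho_jy\rfloor)$ for all $y$ in a neighbourhood of $x$ that does not depend on $j$.

The first edge of a shortest path from $P_j$ to $C_j$ has a label $w\notin U$, which we may take to be independent of $j$. Its wall separates $P_j$ from $C_j$, and so crosses every wall that cuts both $P_j$ and $C_j$. By (W3), $\delta^\pi_c$ vanishes near $x$ for all $c\notin U\cap N(w)$. The set $U\cap N(w)$ is too small to contain a $(k-1)$-octahedron, so Lemma~\ref{lem:diff} proves the claim.

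In particular, $E$ has positive measure. By \eqref{eq:beta}, the inclusion $E\to\R^k$ is Lipschitz with respect to $|\delta^\pi|$. Extend it coordinatewise to a map $F\colon\R^k\to\R^k$ that is Lipschitz with respect to $|\delta^\pi|$, and hence also with respect to the norm. Then $DF$ is the identity matrix $I$ almost everywhere on $E$, and has rank at most $k-2$ almost everywhere else. So the cofactor matrix of $DF$ is $\mathbf 1_E\,I$. By Proposition~\ref{prop:piola}, the distributional gradient of $\mathbf 1_E$ is zero. Hence $E$ has full measure, and since it is closed, $E=\R^k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flats}]
Put $\kappa=1/(4Kk)$. Given $\phi$, a $k$-closed set $U$ and a coset $P$ of $W_U$, call a ball of radius $R$ in $\Z^k$ \emph{good} if its image lies within distance $\kappa R$ of $P$.

\begin{claim}\label{claim:good}
There is $R_0$, independent of $\phi$, $U$ and $P$, such that if some ball of radius at least $R_0$ is good, then every ball of radius $R_0$ is good.
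\end{claim}

\begin{proof}
It suffices to show the following for large $R$: if $B(x,R)$ is good, then so is $B(x',R')$ whenever $\|x-x'\|\le R$ and $R/2\le R'\le2R$. Indeed, we can then shrink the radius to $R_0$ and move the centre step by step.

Suppose there are counterexamples with $R\to\infty$. We may assume that they share the same $U$ and have $x=0$. In the limit at scale $R$ we have $\beta\le\kappa$ on the closed unit ball $B$, while $\beta\not\equiv0$. Define $F\colon B\to\R^k$ by
\[F_i(x)=\min_{y\in B}\bigl(y_i+K|\delta^\pi|(x,y)\bigr).\]
This map is Lipschitz with respect to $|\delta^\pi|$, and \eqref{eq:beta} gives $x_i-2K\kappa\le F_i(x)\le x_i$. So $F$ moves each point by at most $1/2$, and by degree theory $F(B)$ has non-empty interior. By the area formula, $DF$ has rank $k$ on a set of positive measure. The same is then true of $\delta^\pi$, contradicting Lemma~\ref{lem:piola}.
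\end{proof}

Take $D=\kappa R_0$. Part (i) is immediate, since the half-space contains good balls of arbitrarily large radius.

For (ii), take a limit of $\phi$ at large scales and apply Lemma~\ref{lem:diff} at one point of differentiability. A diagonal argument gives translates $\phi_j=\phi(x_j+\cdot)$ and scales $\rho_j\to\infty$ whose limit is exactly $\delta_c(x,y)=|\lambda_c(x-y)|$. It has rank $k$. Choose $c_1,\dots,c_k$ with independent functionals, and let $O=\bigcup_i\{c_i,c_i'\}$ be the octahedron given by Lemma~\ref{lem:diff}. Let $\Omega$ be the parallelepiped $\{0\le\lambda_{c_i}\le1\text{ for all }i\}$.

Fix a large $j$, and consider the images of the $2^k$ corners of $\Omega$ under $x\mapsto\phi_j(\lfloor\rho_jx\rfloor)$. Let $\cH_i$ be the set of walls with label $c_i$ or $c_i'$ that separate the images of the corners with $\lambda_{c_i}=0$ from those with $\lambda_{c_i}=1$. By the form of $\delta$, both labels occur in $\cH_i$. Moreover, for $x,y\in\Omega$, all but $o(\rho_j)$ of the walls with label $c_i$ separating the images of $x$ and $y$ belong to $\cH_i$. For $i\neq l$, every wall of $\cH_i$ crosses every wall of $\cH_l$.

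The convex hull of the images of the corners is finite and has diameter $O(\rho_j)$. Let $C$ be a minimal convex subset of it that is cut by every wall of $\cH=\bigcup_i\cH_i$. Consider a wall $H\notin\cH$ that cuts $C$. By minimality, each of the two parts into which $H$ divides $C$ fails to be cut by some wall of $\cH$. By Helly's property these two walls do not cross $H$, so they lie on opposite sides of $H$. They do not cross each other, so they belong to the same $\cH_i$. Every wall of $\cH_l$ with $l\ne i$ crosses both of them, and hence crosses $H$. Thus the label of $H$ lies in $O(2)$.

It follows that, for any $k$-closed $U\supseteq O(2)$, the set $C$ lies in a coset $P_j$ of $W_U$. This coset is cut by every wall of $\cH$, so $\delta^\pi_{c_i}=\delta_{c_i}$ on $\Omega$ for each $i$. Hence $\delta^\pi$ has rank $k$ on $\Omega$, and $\beta\equiv0$ by Lemma~\ref{lem:piola}. For large $j$ the ball $B(x_j,\rho_j)$ is therefore good for $\phi$ and $P_j$, and Claim~\ref{claim:good} completes the proof.
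\end{proof}

\subsection{The image of a line uses few labels}\label{sec:few}
Let $T$ be the $3$-regular tree, which is the Cayley graph of the RACG of three pairwise non-adjacent vertices.

\begin{lemma}\label{lem:trees}
Let $O$ be an octahedron and let $U\supseteq O$. If $T^b$ quasi-isometrically embeds in $W_U$, then $b\le2|U\setminus O|$.
\end{lemma}

\begin{proof}
Put $m=2|U\setminus O|$. It is enough to rule out $b=m+1$. Extend the embedding, cube by cube, to a continuous quasi-isometric embedding $\phi$ of $T^b$ in the Davis complex $\Sigma$ of $W_U$. For $w\in U\setminus O$, the walls labelled $w$ are dual to a tree $T_w$. Let $\psi\colon\Sigma\to\prod_{w\in U\setminus O}T_w$ be the product of the collapsing maps.

For $z\in\Sigma$, let $v(z)$ be the vertex nearest to the identity in the smallest cube containing $z$. If $\psi(z)=\psi(z')$, then no wall with label in $U\setminus O$ separates $v(z)$ from $v(z')$, so these vertices lie in the same coset of $W_O$.

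Let $t$ be a large prime, and put $h=\lceil\log_2(2t-1)\rceil$ and $R=2bh$. Choose $2t-1$ geodesics $\gamma_a\colon[0,R]\to T$ that start at a common vertex and are at distinct vertices at time $h$. Let $J$ be the join of $b$ copies of their index set. Map $J$ continuously to $T^b$ by
\[\textstyle\sum_i\xi_ia_i\longmapsto\bigl(\gamma_{a_1}(R\xi_1),\dots,\gamma_{a_b}(R\xi_b)\bigr).\]
Every point of $J$ has some $\xi_i\ge1/b$. So points in disjoint faces have images at distance at least $R/b-h=h$.

Compose this map with $\psi\phi$. The image lies in a product of $m/2$ finite trees, which embeds topologically in $\R^m$. Proposition~\ref{prop:tverberg} gives $t$ points of $T^b$, at pairwise distance at least $h$ and within a ball of radius $bR$, that have the same image under $\psi\phi$. For large $t$, applying $v\circ\phi$ yields $t$ distinct vertices in a single coset of $W_O$, at pairwise distance $O(\log t)$, with the implicit constant depending on $\phi$ and $b$. This is impossible, because $W_O$ has polynomial growth.
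\end{proof}

\begin{proposition}\label{prop:few}
There is $D_0$ such that, for every $K$-embedding $f\colon W_A\to W$ and every line $L\subseteq W_A$, at most $s$ labels $c$ satisfy $\diam_cf(L)>D_0$.
\end{proposition}

\begin{proof}
Let $O$ be a $k_0$- or $k_1$-octahedron and let $\theta r/2\le h\le\theta r$. By (R4), a vertex outside $O(h)$ has fewer than $2k_0-\theta r/2+180u\le2k_1-3$ neighbours in $O(h)$. So $O(h)$ is $k_1$-closed, and hence also $k_0$-closed. Let $D$ be a constant for which Proposition~\ref{prop:flats} holds with both $k=k_0$ and $k=k_1$, and put $D_0=2D$.

Let $L=xW_e$, and suppose that the set $Q$ of labels $c$ with $\diam_cf(L)>D_0$ has more than $s$ elements. By (R1), the set $A\cap\lk(e)$ is large. By (R3) it contains a $(k_0-1)$-octahedron, so $L$ lies in a copy $F_0\subseteq W_A$ of $\Z^{k_0}$. It also contains an induced complete multipartite graph with $40u$ parts of size three and $k_0-80u-1$ parts of size two. So $L$ lies in a convex subset
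\[\Pi\cong\Z^{k_0-80u}\times T^{40u}\]
of $W_A$. By a \emph{flat of $\Pi$} we mean a product of bi-infinite geodesics, one in each of the $k_1$ factors. Let $F_1$ be a flat of $\Pi$ containing $L$.

By Proposition~\ref{prop:flats}(ii), there are a $k_0$-octahedron $O_0$ and a $k_1$-octahedron $O_1$ such that $f(F_i)$ lies within distance $D$ of a coset of $W_{U_i}$, where
\[U_0=O_0(\theta r),\qquad U_1=O_1(\theta r/2).\]
A label outside $U_i$ has diameter at most $2D$ on $f(F_i)$, so $Q\subseteq U_0\cap U_1$. Now (R4) gives $|O_0\cap O_1|>200u$, and then (R5) gives $|O_1\setminus O_0|<200u$. Therefore $|O_0\setminus O_1|<280u\le\theta r/2$, which implies $U_1\subseteq U_0$. In particular, $f(F_1)$ lies within distance $D$ of a coset $P$ of $W_{U_0}$.

For any two bi-infinite geodesics in a tree there is a third that shares a ray with each. So every flat of $\Pi$ can be reached from $F_1$ by a finite chain of flats in which consecutive ones share a half-space. Applying Proposition~\ref{prop:flats}(i) along such chains shows that all of $f(\Pi)$ lies within distance $D$ of $P$. Hence $T^{40u}$ quasi-isometrically embeds in $W_{U_0}$. Lemma~\ref{lem:trees} and (R4) now give $40u\le2|U_0\setminus O_0|<40u$, a contradiction.
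\end{proof}

\subsection{The image of a line uses its own labels}\label{sec:own}
Let $\cM$ be a family of disjoint non-edges, viewed as an induced subgraph of the square graph. Its \emph{fan} is
\[X(\cM)=\{x\in[0,\infty)^{\cM}:\text{the members of the support of $x$ are pairwise joined}\}.\]
We identify $e\in\cM$ with the corresponding basis vector. If $x_e=0$ and $x+e\in X(\cM)$, then $\{x+ae:a\ge0\}$ is the \emph{$e$-ray from $x$}. Given a system on $X(\cM)$, a label $c$ is \emph{active} on a ray if $\delta_c$ is not identically zero there.

The next proposition is the combinatorial core of the proof. Graph homomorphisms and colourings have been used before to obstruct embeddings of right-angled groups~\cite{KK,BBP2}. In our setting there is no natural homomorphism, and we have to search for a place where an approximate one appears.

\begin{proposition}\label{prop:fan}
Let $B$ be a large set, and let $\cM$ be a family of at least $|B|/4$ disjoint non-edges in $B$. There is no non-degenerate system on $X(\cM)$ such that $\delta_z\equiv0$ for all $z\in B$ and at most $s$ labels are active on each ray.
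\end{proposition}

\begin{proof}
Suppose there is one. Put $\eta=(q/2)^sq/(64r)$. Call a pair $(\cE,Z)$, with $\cE\subseteq\cM$ and $Z\subseteq V$, \emph{admissible} if $|\cE|\ge\eta^{|Z|}|\cM|$ and $X(\cE)$ carries a non-degenerate system such that:
\begin{itemize}
\item $\delta_z\equiv0$ for all $z\in B$;
\item on each ray, at most $s-|Z|$ labels outside $Z$ are active.
\end{itemize}
The pair $(\cM,\emptyset)$ is admissible, and every admissible pair has $|Z|\le s$. Fix an admissible pair $(\cE,Z)$ with $|Z|$ maximal, and a corresponding system $\delta$. Every family to which we apply (R6) below has size at least $\eta^{s+1}|\cM|\geq np^{O(u^2)}\ge\sqrt n$.

For a set $\sigma\subseteq\cE$ of pairwise joined non-edges, let $\cE_\sigma$ be the set of members of $\cE$ that are joined to every member of $\sigma$.

\begin{claim}\label{claim:popular}
Let $y\in X(\cE)$ have support $\sigma$, and let $c\notin Z$. Then $c$ is active on the $e$-ray from $y$ for fewer than $\eta|\cE|$ members $e$ of $\cE_\sigma$.
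\end{claim}

\begin{proof}
Let $\cE'$ be the set of such $e$, and suppose $|\cE'|\ge\eta|\cE|$. Along a subsequence, the formula
\[\delta'_z(x,x')=\lim_j\,j\,\delta_z(y+x/j,\,y+x'/j)\]
defines a non-degenerate system on $X(\cE')$, and it vanishes for $z\in B$. Consider the $e$-ray from a point $x$ of $X(\cE')$. By continuity, for large $j$ the label $c$ is active for $\delta$ on the $e$-ray from $y+x/j$. So at most $s-|Z|-1$ labels outside $Z\cup\{c\}$ are active on that ray. Any label active for $\delta'$ on the $e$-ray from $x$ is active for $\delta$ on the $e$-ray from $y+x/j$, for all large $j$. Hence $(\cE',Z\cup\{c\})$ is admissible, contradicting maximality.
\end{proof}

\begin{claim}\label{claim:spread}
There are a point $y\in X(\cE)$, with support $\sigma$, and a family $\cE^*\subseteq\cE_\sigma$ with $|\cE^*|\ge\frac12(q/2)^s|\cE|$, such that for every $e\in\cE^*$ some label outside $Z$ is active on the $e$-ray from $y$.
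\end{claim}

\begin{proof}
We enlarge $\sigma$ one element at a time. We maintain the bound $|\cE_\sigma|\ge(q/2)^{|\sigma|}|\cE|$, together with a non-empty open set $Y\subseteq(0,\infty)^\sigma$ on which $\delta_c$ vanishes for every $c\notin Z$. Initially $\sigma=\emptyset$ and $Y=\{0\}$. Since $\delta$ has rank $|\sigma|$ on $Y$, Lemma~\ref{lem:diff} shows that $|\sigma|\le|Z|\le s$ at every stage.

Let $\cE^*$ consist of the members of $\cE_\sigma$ that are joined to at least $q|\cE_\sigma|/2$ others. By (R6)(a), it contains at least half of $\cE_\sigma$. For $e\in\cE^*$, let $Y_e$ be the set of $y\in Y$ such that no label outside $Z$ is active on the $e$-ray from $y$. This set is closed in $Y$.

If some $Y_e$ has non-empty interior $Y'$ in $Y$, replace $\sigma$ by $\sigma\cup\{e\}$ and $Y$ by $Y'+(0,\infty)e$. Both conditions are maintained. After at most $s$ steps we thus reach a stage at which every $Y_e$ is nowhere dense. Choose $y\in Y$ outside all of these finitely many sets.
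\end{proof}

Take $y$ and $\cE^*$ as in Claim~\ref{claim:spread}, and put $t=|\cE^*|$. For each $e\in\cE^*$, choose a label $z(e)\notin Z$ and a point $y_e$ on the $e$-ray from $y$ with $\delta_{z(e)}(y,y_e)>0$. Note that $z(e)\notin B$.

Let $e,e'\in\cE^*$ be joined. Suppose that $z(e)$ is inactive on the $e'$-rays from $y$ and from $y_e$, and that $z(e')$ is inactive on the $e$-rays from $y$ and from $y_{e'}$. Consider $\delta_{z(e)}+\delta_{z(e')}$ on the rectangle with corners $y$, $y_e$, $y_{e'}$ and $y_e+y_{e'}-y$. It takes a value $a>0$ on one pair of opposite sides, a value $a'>0$ on the other pair, and the value $a+a'$ on both diagonals. So it is not tree-like, and $z(e)z(e')$ must be an edge of $\Gamma$.

Now apply Claim~\ref{claim:popular} to each label $z(e)$, at the two points $y$ and $y_e$. The number of joined pairs $\{e,e'\}$ for which $z(e)z(e')$ is not an edge is less than
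\[2\eta|\cE|\,t\le4\eta(2/q)^st^2=\frac{qt^2}{16r}.\]
This contradicts (R6)(b).
\end{proof}

\begin{proposition}\label{prop:own}
There is $D_2$ such that $\diam_cf(L)\le D_2$ for every $K$-embedding $f\colon W_A\to W$, every line $L\subseteq W_A$ of type $e$, and every label $c\notin e$.
\end{proposition}

\begin{proof}
Suppose this fails for some $e$ and some $c\notin e$. Consider all pairs $(f,L)$ with $f$ a $K$-embedding and $L$ of type $e$. Choose a maximal set $Q\ni c$ for which $\min_{z\in Q}\diam_zf(L)$ is unbounded over these pairs. By Proposition~\ref{prop:few} we have $|Q|\le s$. By maximality there is $D_1$ such that, for every such pair,
\begin{equation}\label{eq:max}
\min_{z\in Q}\diam_zf(L)>D_1\quad\Longrightarrow\quad\max_{z\notin Q}\diam_zf(L)\le D_1 .
\end{equation}
Put $B=(A\cap\lk(e))\setminus(N(c)\cup Q)$. This set is large by (R1).

For each $j$, choose $(f_j,L_j)$ so that every label in $Q$ has diameter greater than $D_1+4(Kj+K)$ on $f_j(L_j)$. Right multiplication by $h\in W_B$ with $|h|\le j$ moves the image of each point by at most $Kj+K$. So \eqref{eq:max} applies to each of the parallel lines $L_jh$.

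Choose $x_j,x_j'\in L_j$ with $d_c(f_j(x_j),f_j(x_j'))>4(Kj+K)$, and let $h,h'\in W_B$ have length at most $j$. Then some wall with label $c$ separates
\[\{f_j(x_jh),f_j(x_jh')\}\quad\text{from}\quad\{f_j(x_j'h),f_j(x_j'h')\}.\]
No wall with a label $z\in B$ crosses this wall. So every wall with label $z$ that separates $f_j(x_jh)$ from $f_j(x_jh')$ must also separate $f_j(x_jh)$ from $f_j(x_j'h)$, or $f_j(x_jh')$ from $f_j(x_j'h')$. By \eqref{eq:max},
\begin{equation}\label{eq:vanish}
d_z\bigl(f_j(x_jh),f_j(x_jh')\bigr)\le2D_1\qquad\text{for all }z\in B .
\end{equation}

Let $\cM$ be a maximal family of disjoint non-edges in $B$. The uncovered vertices form a clique, so $|\cM|\ge|B|/4$ by (R2). Map the integer points of $X(\cM)$ to $W_B$ by
\[\iota(x)=\prod_{m=\{a,b\}\in\cM}(ab)^{x_m},\]
where each pair has been given a fixed order. The non-trivial factors commute, and $d(\iota(x),\iota(x'))=2\|x-x'\|$, as one sees by retracting onto each $W_m$. Moreover, $\iota$ maps the integer points of a ray into a line.

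Take a limit of the maps $x\mapsto f_j(x_j\iota(x))$ at scale $\sqrt j$. This is a non-degenerate system on $X(\cM)$. By \eqref{eq:vanish} it has $\delta_z\equiv0$ for all $z\in B$, and by Proposition~\ref{prop:few} at most $s$ labels are active on each ray. This contradicts Proposition~\ref{prop:fan}.
\end{proof}

\subsection{From lines to translations: proof of Theorem~\ref{thm:main}}\label{sec:final}
Fix a $K$-embedding $f\colon W_A\to W$. We shall replace $f(x)$ by a nearby vertex, specified by choosing a side of every wall as in~\cite{Roller}. A similar reconstruction of vertices is used for RAAGs in~\cite{Huang1}.

Say that a non-edge \emph{avoids} $c$ if it is disjoint from $N(c)\cup\{c\}$. By (R1) and (R2) we have:
\begin{itemize}
\item[$(\ast)$] for disjoint $S,S'\subseteq V$ with $|S|\le4$ and $|S'|\le2$, there is a non-edge in $A$ that is joined to $S$ and avoids every vertex of $S'$.
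\end{itemize}

\begin{lemma}\label{lem:side}
There is $D_3$ with the following property. Let $H$ be a wall with label $c$, and let $L\subseteq W_A$ be a line whose type $e$ avoids $c$. Then $d(f(y),H)\to\infty$ as $y$ goes to infinity in $L$. Moreover, all points of $f(L)$ at distance greater than $D_3$ from $H$ lie on the same side of $H$.
\end{lemma}

\begin{proof}
Fix $y_0\in L$. By Proposition~\ref{prop:own}, the number of walls with labels in $e$ that separate $f(y_0)$ from $f(y)$ tends to infinity. None of them crosses $H$, so each separates $f(y_0)$ or $f(y)$ from all edges dual to $H$. Their number is thus at most $d(f(y_0),H)+d(f(y),H)$. This proves the first assertion.

By $(\ast)$, there is a non-edge $e'\subseteq A$ that is joined to $e$ and avoids $c$. Fix an integer $\rho$ with $\rho/K-K>(n+4)D_2$, and take $h\in W_{e'}$ of length $\rho$. Let $y,y'\in L$. By Proposition~\ref{prop:own}, more than $4D_2$ walls with labels in $e'$ separate $f(y)$ from $f(yh)$. At most $2D_2$ such walls separate $f(y)$ from $f(y')$, and at most $2D_2$ separate $f(yh)$ from $f(y'h)$. So some wall $H'$ with label in $e'$ separates $\{f(y),f(y')\}$ from $\{f(yh),f(y'h)\}$.

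Put $D_3=K\rho+K$. If $f(y)$ and $f(y')$ were on opposite sides of $H$, both at distance greater than $D_3$, then $H$ would separate $\{f(y),f(yh)\}$ from $\{f(y'),f(y'h)\}$. Then $H$ would cross $H'$, which is impossible because $e'$ avoids $c$.
\end{proof}

Call the side of $H$ given by Lemma~\ref{lem:side} the side \emph{chosen by $L$}. Parallel lines choose the same side, since their images are at finite Hausdorff distance.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x\in W_A$, and let $H$ be a wall with label $c$. We claim that all lines $xW_e$, with $e\subseteq A$ avoiding $c$, choose the same side of $H$. Suppose first that $e$ and $e'$ avoid $c$ and are joined. By Lemma~\ref{lem:side}, the plane $xW_{e\cup e'}$ contains a point $y$ with $d(f(y),H)>D_3$. This point lies on a line parallel to $xW_e$ and on a line parallel to $xW_{e'}$, so both lines choose the side containing $f(y)$. In general, $(\ast)$ gives a non-edge that avoids $c$ and is joined to both $e$ and $e'$. This proves the claim. Denote the common side by $H^x$.

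Any two of the sides $H^x$ intersect. Indeed, by $(\ast)$ there is a line through $x$ whose type avoids both labels, and its distant points are mapped into both sides. Also, $f(x)\in H^x$ unless $d(f(x),H)\le D_3$, and the number of walls this close to a vertex is bounded by a constant $D$.

By Helly's property, the finitely many sides $H^x$ that miss $f(x)$ have a non-empty intersection, and this intersection meets every other $H^x$. Let $F(x)$ be the projection of $f(x)$ to this intersection. By (W3), $F(x)$ lies in $H^x$ for every wall $H$. In particular $d(F(x),f(x))\le D$, so $F$ is a quasi-isometric embedding.

Now let $v\in A$, and let $H$ have label $c\ne v$. By $(\ast)$, some non-edge $e\subseteq A$ is joined to $\{v\}$ and avoids $c$. The lines $xW_e$ and $xvW_e$ are parallel, so $H^x=H^{xv}$. Thus only walls with label $v$ can separate $F(x)$ from $F(xv)$, and so
\[F(xv)\in\{F(x),\,F(x)v\}.\]
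It follows that $F$ restricts to a $1$-Lipschitz quasi-isometric embedding of each line $xW_e$ into the line $F(x)W_e$. Such a map between lines is onto.

Suppose that $F(xv)=F(x)$ for some $x$ and $v$. Choose a non-edge $e\subseteq A$ that avoids $v$. The lines $xW_e$ and $xvW_e$ have the same image under $F$, so they are at finite Hausdorff distance. However, $d(xh,xvW_e)=|h|+1$ for all $h\in W_e$, a contradiction. Hence $F(xv)=F(x)v$ for all $x\in W_A$ and $v\in A$. Therefore $F(x)=gx$ with $g=F(1)$, as required.
\end{proof}

\subsection{Consequences for the random RACG}
\begin{proof}[Proof of Corollary~\ref{cor:main}]
\textbf{Part (i).} Existence is Theorem~\ref{thm:main} with $A=[n]$. For uniqueness, let $g\neq1$, let $H$ be a wall separating $1$ from $g$, and let $e$ avoid the label of $H$. The lines $W_e$ and $gW_e$ lie on opposite sides of $H$, and $d(x,H)$ is unbounded on $W_e$. So $d(x,gx)$ is unbounded.

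\textbf{Part (ii).} Realize $\Gamma$ and $\Lambda$ as the subgraphs induced on two complementary fixed sets $A$ and $A'$ in $\mathcal G_{n+n',p}$. Theorem~\ref{thm:main} applies to $A$. So a quasi-isometric embedding $W_A\to W_{A'}$ would be at bounded distance from a map $x\mapsto gx$. This is impossible, because for $a\in A$ the pseudometric $d_a$ vanishes on $W_{A'}$ and is unbounded on $gW_A$.

\textbf{Part (iii).} Let $\psi\colon G\to W$ be a quasi-isometry with quasi-inverse $\bar\psi$. For $\gamma\in G$, the maps $x\mapsto\psi(\gamma\bar\psi(x))$ are $K$-embeddings for a single $K$. Each is therefore within a uniform distance of left multiplication by some $\chi(\gamma)\in W$. By the uniqueness in (i), $\chi$ is a homomorphism. Evaluating at $x=1$ shows that $\chi$ is at bounded distance from $\psi$. So $\chi$ is a quasi-isometry, and hence has finite kernel and image of finite index.

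\textbf{Part (iv).} The group $W$ has exponential growth, so a RAAG quasi-isometric to it has two non-commuting standard generators $a$ and $b$. By (i), every quasi-isometric embedding of this RAAG into itself is coarsely surjective. The endomorphism that squares each standard generator doubles word lengths, so it is such an embedding. Retracting onto the free group $\langle a,b\rangle$ shows that $(ab)^m$ is at distance at least $2m-1$ from its image, a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have not tried to optimize $\alpha$, but our method needs $r$ to be large, and it says nothing when $p\to1$. Thus Question~1.2 of~\cite{BCF}, which concerns all $p$ above the connectivity threshold for squares, is settled here only for $n^{-\alpha}\le p\le1-\varepsilon$.

\begin{question}
For which $p$ is every quasi-isometric embedding of the random RACG into itself a.a.s.\ at bounded distance from a left multiplication?
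\end{question}

Some upper bound on $n'$ is needed in Corollary~\ref{cor:main}(ii), since for very large $n'$ the graph $\Lambda$ contains $\Gamma$ as an induced subgraph. Our bound comes from Proposition~\ref{prop:fan}, where the size of the family can drop by a factor $p^{O(s^2)}$.

\begin{question}
Let $p=1/2$. How large must $n'$ be for $W_\Gamma$ to embed quasi-isometrically in an independent random RACG on $n'$ generators? Is a polynomial in $n$ enough?
\end{question}

Finally, we used the linear lower bound on distances every time we passed to a rescaled limit. We do not know whether it can be dispensed with.

\begin{question}
Does Theorem~\ref{thm:main} remain true for coarse embeddings?
\end{question}

\end{document}
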